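\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\title{The linear Shafarevich conjecture for quasi-K\"ahler spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

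\begin{abstract}
Let $X$ be a normal Zariski open subset of a compact complex space bimeromorphic to a K\"ahler manifold. We show that if $\pi_1(X)$ has a complex linear representation with finite kernel, then the universal cover of $X$ is Zariski open in a holomorphically convex space. This removes the algebraicity hypothesis from a theorem of Bakker, Brunebarbe and Tsimerman. No condition is imposed on the unipotent radical or on the monodromy at infinity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Shafarevich asked whether the universal cover of a projective manifold must be holomorphically convex, that is, proper over a Stein space. The recent preprints \cite{OA1,OA2} give counterexamples, so a hypothesis on the fundamental group is needed. The most successful one has been linearity.

For projective manifolds, the reductive case is due to Eyssidieux \cite{Eys} and the linear case to Eyssidieux--Katzarkov--Pantev--Ramachandran \cite{EKPR}. Their theorem has been extended in two directions. One keeps compactness and gives up algebraicity. Campana--Claudon--Eyssidieux \cite{CCE} treated compact K\"ahler manifolds, Liu \cite{Liu} has given a new proof for surfaces, and Deng has announced the normal compact case \cite{Den}. The other keeps algebraicity and gives up compactness. After work on Shafarevich morphisms in \cite{Bru,DYK}, Bakker--Brunebarbe--Tsimerman \cite{BBT} treated all normal algebraic spaces. Their proof uses Lefschetz curves and Galois conjugates of the variety, and a K\"ahler manifold has neither in general.

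We give up both hypotheses. A \emph{quasi-K\"ahler space} is a dense analytic Zariski open subset $X$ of a compact complex space $\bar X$ bimeromorphic to a K\"ahler manifold. All the spaces just mentioned are of this kind.

\begin{thm}\label{main}
Let $X$ be a connected normal quasi-K\"ahler space, and suppose that $\pi_1(X)$ has a finite-dimensional complex representation with finite kernel. Then $X$ is a dense Zariski open subset of an analytic Deligne--Mumford stack $X^+$, the quotient of a normal complex space by a finite group, such that
\begin{enumerate}
\item $\pi_1(X)\to\pi_1(X^+)$ is surjective with finite kernel;
\item the universal cover of $X^+$ is a holomorphically convex complex space.
\end{enumerate}
Moreover, the universal cover of $X$ is a dense Zariski open subset of a holomorphically convex space.
\end{thm}

For algebraic $X$ this is \cite[Theorem 1.1]{BBT}. There is also a statement for representations with arbitrary kernel. Call a representation $\rho$ of $\pi_1(X)$ \emph{nonextendable} if it has infinite image on every punctured disc in $X$ that extends to a holomorphic disc in $\bar X$ with centre outside $X$. Call it \emph{large} if it has infinite image on the normalization of every positive-dimensional irreducible Zariski closed subset of $X$.

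\begin{thm}\label{cover}
Let $X$ be a connected normal quasi-K\"ahler space. Every nonextendable complex representation of $\pi_1(X)$ becomes trivial on some holomorphically convex Galois covering of $X$.
\end{thm}

\begin{cor}\label{stein}
Let $X$ be a connected normal quasi-K\"ahler space.
\begin{enumerate}
\item If $\pi_1(X)$ has a large nonextendable complex representation, the universal cover of $X$ is Stein.
\item If $\pi_1(X)$ has a complex representation with infinite image, the universal cover of $X$ has a nonconstant holomorphic function.
\end{enumerate}
\end{cor}

We treat complex coefficients only, and we do not claim that $X^+$ is again quasi-K\"ahler. Nor do we give an analogue of the absolute Hodge subsets of \cite[Theorem 1.2]{BBT}, whose definition involves Galois conjugates of $X$.

The proof is a reduction to the algebraic case. It has three ingredients.

\subsection{The algebraic case}
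We use the results of \cite{BBT} in the following form.

\begin{thm}[{\cite[Theorem 1.3 and Corollary 1.5]{BBT}}]\label{bbt}
Let $S$ be a connected normal algebraic space and $\tau$ a complex representation of $\pi_1(S)$ with torsion-free image. There is a dominant morphism $S\to Y$ to a connected normal algebraic space such that $\tau$ is pulled back from a large nonextendable representation of $\pi_1(Y)$. The universal cover of $Y$ is Stein.
\end{thm}

In \cite{BBT} the target is a stack whose inertia groups embed in the monodromy group. They are trivial here because the image of $\tau$ is torsion-free.

\subsection{The fibres of the algebraic reduction}
Let $X$ be smooth. After a modification, the algebraic reduction of $\bar X$ is a morphism $f:\bar X\to\bar S$ with connected fibres onto a projective manifold, such that $\bC(\bar X)=\bC(\bar S)$. Let $\bar F$ be a general fibre and $F=\bar F\cap X$.

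\begin{thm}\label{fibre}
With this notation, the following hold.
\begin{enumerate}
\item For every complex representation $\rho$ of $\pi_1(X)$, the group $\rho(\pi_1(F))$ is virtually nilpotent.
\item The meridians around $\bar F\setminus F$ are central in the Malcev Lie algebra of $\pi_1(F)$, and the quotient by their span is $H_1(\bar F,\bQ)$.
\end{enumerate}
\end{thm}

In the compact case such statements go back to Mok \cite{Mok} and Zuo \cite{Zuo}; see \cite{CCE}. For the related nilpotency and two-step theorems on special varieties, see \cite{CDY,CDHP,OA3}. The proof needs pluriharmonic maps of infinite energy, a tool introduced in this context by Jost--Zuo \cite{JZ}. The constructions of Mochizuki \cite{Moc} and of Brotbek--Daskalopoulos--Deng--Mese \cite{BDDM,DM} use hyperplane sections, so we give a direct construction on K\"ahler manifolds.

\subsection{Auxiliary torsors}
By Theorem \ref{fibre}, the monodromy is algebraic modulo a normal subgroup $N$ which is nilpotent with two layers. We must produce holomorphic functions that detect these layers. The difficulty is that $N$ can lie deep inside a unipotent radical on which the reductive part acts with no evident Hodge structure.

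We pull $X$ back to an abelian scheme over the algebraic base, and then to a torus torsor. This makes the obstructions vanish and moves the unknown part of the monodromy to a larger algebraic variety, where Theorem \ref{bbt} applies. What remains is handled by iterated integrals of length at most two. The covering of $X$ is recovered as a closed submanifold of a covering of the enlarged space. Handling a unipotent radical by affine bundles over a Stein space follows \cite{EKPR,BBT}. The comparison of K\"ahler torus fibrations with algebraic ones is in the spirit of \cite{CHL}.

\subsection{Outline}
Section \ref{s:harm} constructs the pluriharmonic maps, and Section \ref{s:red} proves Theorem \ref{fibre}. Section \ref{s:conv} constructs holomorphically convex coverings of manifolds that are trivial over prescribed curves. Section \ref{s:proofs} deduces the main theorems.

\subsection{Notation}
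Representations are finite-dimensional. A quasi-K\"ahler manifold is connected and is written $X=\bar X\setminus D$, with $\bar X$ a compact K\"ahler manifold and $D$ a simple normal crossing divisor. Morphisms extend meromorphically to the compactifications, and Zariski closed subsets extend to analytic subsets. Finite \'etale covers of normal quasi-K\"ahler spaces are quasi-K\"ahler.

A linear group is \emph{neat} if the eigenvalues of each element generate a torsion-free group. Every finitely generated complex linear group has a neat subgroup of finite index \cite[Chapter VI]{Rag}. Neatness passes to subgroups and to images under algebraic representations of the Zariski closure. In particular, the Zariski closure of a neat group is connected. A representation is neat if its image is.

\section{Pluriharmonic maps of infinite energy}\label{s:harm}

In this section $X=\bar X\setminus D$ is a quasi-K\"ahler manifold of dimension $n$, and $\omega_0$ is a K\"ahler form on $\bar X$. After blowing up strata, we assume that the intersections $D_i\cap D_j$ of components of $D$ are connected. Let $\rho$ be an action of $\pi_1(X)$ on a space $\Delta$ of one of two kinds.
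\begin{itemize}
\item[(A)] $\Delta=\mathrm{SL}_r(\bC)/\mathrm{SU}(r)$, and $\rho$ is an irreducible representation.
\item[(B)] $\Delta$ is the building of a split simple group over a $p$-adic field, and $\rho$ has Zariski dense image.
\end{itemize}
In both cases $\rho$ fixes no point at infinity.

Let $s_i$ be the canonical section of $\cO(D_i)$. Choose metrics for which $t_i=-\log\|s_i\|^2$ is so large that
\[\omega=\omega_0-\sum_i\ddb\log t_i\]
is K\"ahler on $X$. This metric is complete, and its volume form $dV$ has finite mass. The form $\Theta_i=\ddb t_i$ extends smoothly to $\bar X$ and represents $2\pi[D_i]$. We write $|\cdot|_{\log}$ for norms taken with a smooth metric on $T_{\bar X}(-\log D)$.

\begin{thm}\label{harm}
There is a locally Lipschitz $\rho$-equivariant pluriharmonic map $u:\tilde X\to\Delta$ with $\int_X|du|^2_{\log}\,dV<\infty$.
\end{thm}

In case (B), pluriharmonic means that $u$ is harmonic and $\partial\bar\partial u=0$ on the regular set, where $u$ locally takes values in an apartment. The complement of this set has Hausdorff codimension at least two \cite[Theorem 6.4]{GS}.

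\subsection{The metric}
A \emph{chart} is a small polydisc, relatively compact in a coordinate neighbourhood, in which the components of $D$ are $D_i=\{z_i=0\}$ for $i\in I$. Put $y_i=-\log|z_i|^2$, so that $t_i-y_i$ is smooth. Let $\xi_i$ be the real vector field generating $z_i\mapsto e^{2\pi\ii s}z_i$. Set
\[(\ell_a,e_a)=(t_a,\,t_az_a\partial/\partial z_a)\quad(a\in I),\qquad(\ell_a,e_a)=(1,\,\partial/\partial z_a)\quad(a\notin I).\]

Call a matrix \emph{small} if its $(a,b)$ entry is $O(1/\ell_a\ell_b)$. Call a function $g$ \emph{slow} if it is bounded and $\xi_ig=O(t_i^{-3})$ for all $i\in I$. Slow functions form an algebra, closed under inverting functions that are bounded away from zero. This algebra contains the smooth functions on the closed chart and the functions $1/t_i$, $t_i/y_i$, $t_iz_i$ and $t_i\bar z_i$.

We have
\begin{equation}\label{dt}
\partial t_i(e_a)=-t_i\delta_{ia}+O(1/\ell_a).
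\end{equation}
So the matrix of $\omega$ in the frame $(e_a)$ is $M=1+B$ with $B$ small. It is uniformly positive and has slow entries. Its inverse $M^{-1}=1-B+BM^{-1}B$ has the same properties. Up to a fixed normalization, the energy density of a map $u$ therefore satisfies
\begin{align}
|du|^2&=\sum_{i\in I}t_i^2\big(|du(\xi_i)|^2+|du(J\xi_i)|^2\big)+O(|du|^2_{\log}),\label{e1}\\
|du|^2&\geq\sum_{i\in I}(t_i^2-K)\big(|du(\xi_i)|^2+|du(J\xi_i)|^2\big)+c\,|du|^2_{\log}\label{e2}
\end{align}
for constants $K,c>0$. For \eqref{e2}, note that the error in \eqref{e1} is given in the logarithmic frame by a bounded Hermitian matrix whose block with $a,b\notin I$ is uniformly positive. We shrink the charts so that $t_i^2\geq2K$. We then fix a finite cover of $\bar X$ by charts and a subordinate smooth partition of unity $(\psi)$.

The measure $dV$ is a slow multiple of a rotation-invariant measure. This gives the following \emph{averaging rule}. Let $g$ be slow and supported in a chart. Replacing a function $h$ by its mean over the orbits of $\xi_i$ changes $\int gt_i^2h\,dV$ by
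\[O\Big(\int t_i^{-1}|h|\,dV\Big),\]
where the integral is over the orbits meeting the support of $g$. The same holds for $\int gt_it_jh\,dV$ and means over two-dimensional tori, provided that $t_i$ and $t_j$ are comparable on the support of $g$.

\subsection{Local monodromy}
In a chart, the meridians act by commuting isometries $\gamma_i$. In case (A), triangularize them simultaneously and let $\lambda_i\in\bR^r$ be the vector of logarithms of the absolute values of the diagonal entries. In case (B) they are semisimple isometries, so they preserve a flat and act on it by translations $\lambda_i$ \cite[II.6--II.7]{BH}. In both cases $\prod\gamma_i^{m_i}$ has translation length $|\sum m_i\lambda_i|$. The numbers $\Lambda_{ij}=\langle\lambda_i,\lambda_j\rangle$ do not depend on the chart. Put $\Lambda_{ij}=0$ if $D_i\cap D_j=\emptyset$.

\begin{lem}\label{top}
If $n\geq2$, then $\sum_{i,j}\Lambda_{ij}\,D_i\cdot D_j\cdot[\omega_0]^{n-2}=0$.
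\end{lem}

\begin{proof}
The centralizer of $\gamma_i$ has a real character taking the value $\Lambda_{ij}$ on $\gamma_j$. In case (A) it is
\[\gamma\mapsto\sum_\mu\log|\mu|\cdot\log|\det(\gamma|V_\mu)|,\]
where the $V_\mu$ are the generalized eigenspaces of $\gamma_i$. In case (B) it is $|\lambda_i|$ times the translation along the axes of $\gamma_i$, and zero if $\lambda_i=0$.

For a tubular neighbourhood $U$ of $D_i$, the meridian of $D_i$ is central in $\pi_1(U\setminus D)$. We obtain a class in $H^1(U\setminus D,\bR)$ with residues $\Lambda_{ij}$. By the Gysin sequence, $\sum_j\Lambda_{ij}[D_j]$ vanishes in $H^2(U,\bR)$. Restrict to $D_i$, multiply by $[\omega_0]^{n-2}$, and sum over $i$.
\end{proof}

\begin{lem}\label{model}
There is a locally Lipschitz equivariant map $u_0$ such that, in each chart, the functions
\[|du_0|^2_{\log},\qquad t_i^2|du_0(J\xi_i)|^2,\qquad t_i^2\big(|du_0(\xi_i)|^2-\Lambda_{ii}\big)\]
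are integrable.
\end{lem}

\begin{proof}
In a chart put $\vartheta_i=\arg(z_i)/2\pi$ and $y=2+\sum y_i$. In case (B), use the map $o+\sum\vartheta_i\lambda_i$ into the invariant flat. In case (A), choose commuting upper triangular logarithms $A_i$ of the $\gamma_i$ and use
\[\exp\Big(\sum\vartheta_iA_i\Big)\operatorname{diag}(y^{r-1},y^{r-3},\dots,y^{1-r})\cdot o.\]
Each of these local maps $v$ is equivariant and satisfies
\[|dv|_{\log}=O(1),\qquad|dv(J\xi_i)|=O(y^{-1}),\qquad|dv(\xi_i)|\leq|\lambda_i|+O(y^{-2}).\]
Each lies within $O(\log y)$ of an equivariant map that extends continuously to the real oriented blow-up along $D$. So on overlaps two local maps are at distance $O(\log y)$.

Let $u_0$ be their barycentre with weights $\psi$. The barycentre is $1$-Lipschitz for the Wasserstein distance \cite[Theorem 6.3]{Stu}. The functions $\xi_i\psi$ and $(J\xi_i)\psi$ are $O(|z_i|)$, and a change of chart alters $\xi_i$ by a field of logarithmic norm $O(|z_i|)$. Hence $|du_0|_{\log}=O(\log y)$, and the other two estimates hold for $u_0$ with an additional error $O(|z_i|\log y)$.

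The three functions in the statement are thus bounded above by a multiple of $\log^2y$, which is integrable. The third is integrable from below as well, because the mean of $|du_0(\xi_i)|^2$ over each orbit of $\xi_i$ is at least $\Lambda_{ii}$.
\end{proof}

\subsection{Proof of Theorem \ref{harm}}
For an equivariant map $u$, let $\varepsilon_i$ be the mean of $|du(\xi_i)|^2-\Lambda_{ii}$ over the orbits of $\xi_i$. Comparison with the translation length gives $\varepsilon_i\geq0$. Put
\[\mathcal N(u)=\int|du|^2_{\log}\,dV+\sum_\psi\sum_{i\in I}\int\psi\,t_i^2\big(\varepsilon_i+|du(J\xi_i)|^2\big)\,dV.\]

\medskip\noindent\emph{Step 1. There is a harmonic equivariant map with $\mathcal N(u)<\infty$.}

Exhaust $X$ by smooth relatively compact domains. Let $u_m$ be the energy-minimizing equivariant map that equals $u_0$ outside the $m$-th domain \cite[\S2]{KS}. Then $\int(|du_m|^2-|du_0|^2)\,dV\leq0$.

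For a constant $R$, let $w_i$ equal $t_i^2-K$ where $y_i\geq R$, and zero elsewhere. By \eqref{e1} and Lemma \ref{model}, $|du_0|^2-\sum w_i\Lambda_{ii}$ is integrable in each chart. So \eqref{e2} and the averaging rule give
\[c\int|du_m|^2_{\log}+\sum_{\psi,i}\int\psi\,w_i\big(\varepsilon_i+|du_m(J\xi_i)|^2\big)\leq K_R+\frac{K'}{R}\int|du_m|^2_{\log}.\]
Here all the integrals are finite, $K_R$ is independent of $m$, and $K'$ is independent of $m$ and $R$. Taking $R$ large shows that $\mathcal N(u_m)$ is bounded.

The maps $u_m$ are therefore uniformly Lipschitz on compact sets \cite[\S2.4]{KS}. Their values at a base point stay bounded, since otherwise they would accumulate at a fixed point at infinity. A subsequence converges locally uniformly to a harmonic map $u$. Lower semicontinuity of directional energies gives $\mathcal N(u)<\infty$.

\medskip\noindent\emph{Step 2. This map is pluriharmonic.}

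We may assume $n\geq2$. Let $\Omega$ be the real $(1,1)$-form given by
\[\Omega(v,Jw)=\langle du(v),du(w)\rangle+\langle du(Jv),du(Jw)\rangle.\]
The Siu--Sampson formula states that
\begin{equation}\label{siu}
\int\chi\,Q\,dV=\int\ddb\chi\wedge\Omega\wedge\omega^{n-2}
\end{equation}
for smooth compactly supported $\chi$. Here $Q\geq0$, and $Q=0$ implies pluriharmonicity. In case (B) the integration by parts is justified by the cutoff functions of \cite[Theorem 6.4]{GS}, as in \cite[\S7]{GS}.

Take $\chi_T=\prod_i\chi(t_i/T)$, where $\chi\geq0$ is smooth, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$. It suffices to show that the right side of \eqref{siu} tends to zero as $T\to\infty$. Put
\[\Omega_0=c_0\sum_{i,j}\Lambda_{ij}\,\ii\,\partial t_i\wedge\bar\partial t_j,\]
with $c_0$ chosen so that $\Omega_0(\xi_i,J\xi_j)=\Lambda_{ij}+O(|z_i|+|z_j|)$. Then
\[\int\ddb\chi_T\wedge\Omega_0\wedge\omega^{n-2}=-c_0\sum_{i,j}\Lambda_{ij}\int\chi_T\,\Theta_i\wedge\Theta_j\wedge\omega^{n-2}.\]
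The metric $\omega$ is complete of finite volume, and $\omega-\omega_0$ is the differential of a bounded form. So in the limit we may replace $\omega$ by $\omega_0$. The limit is zero by Lemma \ref{top}.

It remains to treat $\Omega-\Omega_0$. By \eqref{dt}, the matrix of $\ddb\chi_T$ in the frame $(e_a)$ is the real symmetric matrix $(t_it_j\,\partial^2\chi_T/\partial t_i\partial t_j)$ plus a small matrix. The $(i,j)$ entry of the former is supported where $t_i,t_j\in[T,2T]$. All entries are slow, uniformly in $T$.

For $(1,1)$-forms $\eta$ and $\eta'$, the product $\eta\wedge\eta'\wedge\omega^{n-2}$ is a constant multiple of
\[\big(\tr(M^{-1}\eta)\tr(M^{-1}\eta')-\tr(M^{-1}\eta M^{-1}\eta')\big)\,dV.\]
Hence $\ddb\chi_T\wedge(\Omega-\Omega_0)\wedge\omega^{n-2}$ has density
\begin{equation}\label{dens}
\sum_{i,j\in I}g_{ij}\,t_it_j\big(\langle du(\xi_i),du(\xi_j)\rangle-\Lambda_{ij}\big)+O\Big(1+|du|^2_{\log}+\sum_{i\in I}t_i^2|du(J\xi_i)|^2\Big).
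\end{equation}
The $g_{ij}$ are uniformly slow, and $t_i$ and $t_j$ are comparable on the support of $g_{ij}$. The whole density is supported where $\max_it_i\geq T$.

The error term contributes $o(1)$ because $\mathcal N(u)<\infty$. So do the terms with $i=j$, by the averaging rule. For $i\neq j$, compare the orbits of $\xi_i\pm\xi_j$ with the translation lengths of $\gamma_i\gamma_j^{\pm1}$. Writing a bar for the mean over the two-dimensional torus, we get
\[\Big|\,\overline{\langle du(\xi_i),du(\xi_j)\rangle}-\Lambda_{ij}\Big|\leq\tfrac12(\bar\varepsilon_i+\bar\varepsilon_j).\]
By the averaging rule, the remaining terms of \eqref{dens} also contribute $o(1)$. Thus $Q=0$.\qed

\subsection{Spectral forms}
In case (A), $u$ defines a harmonic bundle. Its \emph{spectral forms} are the eigenvalues of the Higgs field $\theta$. In case (B) they are the forms $\partial(\beta\circ u)$ on the regular set, where $\beta$ runs over the roots.

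\begin{cor}\label{spec}
There is a proper generically finite surjection $X'\to X$ of quasi-K\"ahler manifolds on which the spectral forms become single-valued logarithmic one-forms.
\end{cor}

\begin{proof}
The $k$-th elementary symmetric function of the spectral forms is a holomorphic section of $\Sym^k\Omega^1_X$. In case (B) it extends over the singular set of $u$ because it is locally bounded. Let $h$ be one of its coefficients in a logarithmic frame. Then $|h|^{2/k}$ is plurisubharmonic and integrable for $dV$. The mean value inequality in the coordinates $\log z_i$ gives $|h|^{2/k}=O(\prod t_i^2)$, so $h$ extends across $D$.

The tuples of logarithmic covectors with these symmetric functions therefore form an analytic space that is finite and surjective over $\bar X$. Take a log resolution of a dominant component.
\end{proof}

\section{Local systems and the algebraic reduction}\label{s:red}

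In this section we prove Theorem \ref{fibre}. The main case is that of algebraic dimension zero.

\subsection{Two lemmas on fibrations}

\begin{lem}\label{const}
Let $f:\bar X\to\bar S$ be the algebraic reduction, $\cE$ a coherent sheaf on $\bar X$, and $\bar F$ a general fibre. If sections of $\cE|_{\bar F}$ are linearly dependent at the general point of $\bar F$, then they are linearly dependent over $\bC$ modulo torsion.
\end{lem}

\begin{proof}
Since $\bar S$ is projective, $f_*\cE$ is generically spanned by finitely many meromorphic sections. View them as sections of $\cE$, and choose a maximal subfamily that is independent over $\bC(\bar X)$. Modulo torsion, the others are combinations of these with coefficients in $\bC(\bar X)=\bC(\bar S)$. On a general fibre the coefficients are constant and the subfamily stays generically independent. By generic base change, it spans $H^0(\bar F,\cE|_{\bar F})$ modulo torsion.
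\end{proof}

We will apply this to countably many sheaves, so we take $\bar F$ very general. The assertions of Theorem \ref{fibre} are topological, and hence then hold for the general fibre.

\begin{lem}\label{descent}
Let $X$ be a quasi-K\"ahler manifold and $f:\bar X\to\bar S$ a morphism with connected fibres onto a projective variety. Let $\tau$ be a complex representation of $\pi_1(X)$ that has torsion-free image and is trivial on the general fibre. Then $\tau$ is the pullback of a large nonextendable representation under a dominant morphism $s:X\to Y$, where $Y$ is a normal algebraic space with Stein universal cover. The map $s$ factors meromorphically through $f$, and it is proper if $\tau$ is nonextendable.
\end{lem}

\begin{proof}
Over a smooth Zariski open $S^\circ\subset\bar S$, the map $f|_X$ is a topological fibre bundle, so $\tau$ descends to $S^\circ$. Theorem \ref{bbt} gives $S^\circ\to Y$. Compactify $Y$, and let $\bar X'\to\bar X$ resolve the meromorphic map to $\bar Y$.

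Every point of $\bar X'$ is the centre of a disc whose other points lie over $X\cap f^{-1}(S^\circ)$. If the centre lies over $X$, the monodromy is trivial, so by nonextendability the centre maps into $Y$. The fibres of $\bar X'\to\bar X$ over $X$ are compact and connected with trivial monodromy, so they are contracted by largeness. This gives $s$.

Conversely, if the centre maps into $Y$, the monodromy is trivial. When $\tau$ is nonextendable, the centre then lies over $X$. Hence $s$ is proper.
\end{proof}

\subsection{Algebraic dimension zero}
The quasi-Albanese $A$ of $X$ is an extension of a compact torus by some $(\bC^*)^k$. Its invariant one-forms correspond to the logarithmic one-forms on $X$. Let $\bar A$ be the associated $(\mathbb P^1)^k$-bundle. After blowing up in $D$, the Albanese map is a morphism $a:\bar X\to\bar A$.

\begin{lem}\label{alb}
Suppose $\bC(\bar X)=\bC$. Then $a$ is surjective, and there is an analytic subset $\Xi\subset\bar A$ of codimension at least two such that a nonzero section of $\Omega^1_{\bar X}(\log D)$ vanishes only in $a^{-1}(\Xi)$. Over $A\setminus\Xi$, the map $a|_X$ is a fibre bundle with connected fibres. The image of the fundamental group of a fibre contains the commutator subgroup of $\pi_1(X)$.
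\end{lem}

\begin{proof}
By Lemma \ref{const}, a basis of logarithmic one-forms is generically independent. So $a$ is surjective and $\bC(\bar A)=\bC$. Hence $\bar A$ has only finitely many prime divisors \cite{FF}. They are invariant under translation, so none of them meets $A$.

Let $\Xi$ be the image of the locus where the basis is dependent. Sard's theorem on the strata of $(\bar X,D)$ shows that $\Xi\neq\bar A$. Consider the fibre over a general point of a boundary divisor $\{w=0\}$ of $\bar A$. At each of its points, $d\log w$ has a nonzero residue, and the other coordinates are submersive on the stratum through that point. So $\Xi$ contains no boundary divisor, and it has codimension at least two.

Over $A\setminus\Xi$ all strata are submersive, and Ehresmann's theorem applies. The remaining assertions follow from the homotopy sequence, because $\pi_1(X)$ surjects onto the abelian group $\pi_1(A)=\pi_1(A\setminus\Xi)$.
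\end{proof}

We will also use Simpson's estimate. For a harmonic bundle on a disc, $|\theta|$ at the centre is bounded in terms of the rank, the radius, and a bound for the eigenvalues of $\theta$. See \cite[Lemma 2.7]{Sim} and \cite[Proposition 2.1]{Moc2}.

\begin{prop}\label{azero}
If $\bC(\bar X)=\bC$, then $\pi_1(X)$ has no Zariski dense representation in a simple adjoint complex group $G$.
\end{prop}

\begin{proof}
Suppose there is one. We first specialize it to a Zariski dense representation $\rho$ in $G(k)$, where $k$ is a number field and $G$ is split. To do so, it suffices to keep the adjoint representation absolutely irreducible and the image infinite. The first condition is open. By Jordan's theorem, the second follows from an open condition $[\gamma^m,\delta^m]\neq1$, with $m$ depending only on $G$.

After a finite cover, the image $\Gamma$ of $\rho$ is torsion-free. We then enlarge $X$ by removing from $D$ every component whose meridian is trivial in $\Gamma$. These operations, and the covers of Corollary \ref{spec}, preserve the hypothesis on meromorphic functions.

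\medskip\noindent\emph{Step 1. $\Gamma$ is bounded at every finite place of $k$.}

Apply Theorem \ref{harm} to the building and pass to the cover $X'$ of Corollary \ref{spec}. The spectral forms vanish on the Albanese fibres, so $u$ is constant along them. By Lemma \ref{alb}, the commutator subgroup of a finite index subgroup $\Gamma'\subset\Gamma$ is bounded. It is also Zariski dense, so it spans an order in the endomorphism algebra of the Lie algebra of $G$. The group $\Gamma'$ normalizes this order and is therefore bounded.

It follows that $\Gamma$ is discrete in the product of the groups $G(\bC)$ over the embeddings of $k$ in $\bC$.

\medskip\noindent\emph{Step 2. For each embedding, the Higgs field of the adjoint local system is nilpotent.}

Apply Theorem \ref{harm}, pass to $X'$, and use Lemma \ref{alb} there. Distinct spectral forms differ at every point outside $a^{-1}(\Xi)$. So the projector $p$ onto one generalized eigenspace of $\theta$ is holomorphic on $X'\setminus a^{-1}(\Xi)$, and it commutes with $\theta$. By Hitchin's equation, the Levi form of $|p|^2$ is $|\partial p|^2+|[\theta^*,p]|^2$.

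Near any point of $\bar X'\setminus a^{-1}(\Xi)$, choose a holomorphic logarithmic vector field $v$ on which distinct spectral forms take distinct values. Its flow lines are discs of a fixed radius on which the eigenvalues of $\theta(v)$ are bounded. By Simpson's estimate $\theta(v)$ is bounded, and hence so is $p$.

Thus $|p|^2$ is constant on the Albanese fibres and descends to a plurisubharmonic function on $\bar A\setminus\Xi$. This function extends over $\Xi$ and is constant. So $p$ is flat, and irreducibility gives $p=1$. All the spectral forms therefore coincide, and they vanish because $\tr\theta=0$.

\medskip\noindent\emph{Step 3. Conclusion.}

Let $u:\tilde X\to\Delta$ be the product of the archimedean maps, and let $\theta$ be the sum of their Higgs fields. The group $\Gamma$ acts freely and properly on $\Delta$. By Step 2 and Simpson's estimate, $u$ is Lipschitz for $\omega$.

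As in Griffiths' argument for period maps, $X\to\Gamma\backslash\Delta$ is proper. Indeed, through the points of a sequence tending to $D$ there are meridians whose lengths tend to zero. If the images of the points converged, these meridians would be trivial in $\Gamma$.

If $du(v)=0$, then $\theta(v)$ is skew-Hermitian and nilpotent, hence zero. Let $r$ be the generic rank of $v\mapsto\theta(v)$. We have $r>0$ because $\Gamma$ is infinite. On the open set where the rank is $r$, the fibres of $X\to\Gamma\backslash\Delta$ are complex submanifolds of codimension $r$. They have finite volume, being semianalytic and relatively compact in $X$. By Bishop's theorem, their closures are compact analytic subsets of $X$.

The cycle space of $\bar X$ has countably many irreducible components, all compact \cite{Fuj}. So one component contains a family of irreducible components of these closures that is Zariski dense in $\bar X$. The form $\omega_\theta=\ii\tr(\theta\wedge\theta^*)$ is closed and semipositive, so it vanishes on every member of that component contained in $X$. Exactly one member therefore passes through a general point. We obtain a dominant meromorphic map $\bar X\dashrightarrow\bar B$ to a compact K\"ahler manifold of dimension $r$. The harmonic bundle descends to the complement $B$ of a normal crossing divisor $E$, and $\omega_\theta$ is generically K\"ahler on $B$.

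Curvature decreases in holomorphic subbundles, and $\theta(v)$ is nilpotent. So, with positive constants $c,c'$,
\[\operatorname{Ric}_{\omega_\theta}(v,\bar v)\leq-c\,\frac{|[\theta(v),\theta(v)^*]|^2}{|\theta(v)|^2}\leq-c'\,|\theta(v)|^2.\]
Simpson's estimate bounds $\omega_\theta$ by a multiple of the Poincar\'e metric near $E$. Thus $\omega_\theta^r$ defines a semipositive singular metric on $K_{\bar B}+E$, strictly positive on an open set. By \cite{Bou}, $K_{\bar B}+E$ is big. This contradicts $\bC(\bar X)=\bC$.
\end{proof}

\subsection{Proof of Theorem \ref{fibre}(1)}
We argue by induction on $\dim X$. A finite \'etale cover of $X$ replaces $F$ by a finite \'etale cover, so we may assume that $\rho$ is neat. The Zariski closure $N$ of $\rho(\pi_1(F))$ is then connected, and it is normal in the Zariski closure of the image of $\rho$.

Suppose $N$ is not solvable. Then $\pi_1(X)$ has a neat representation in a simple adjoint group $G$ for which $\pi_1(F)$ has dense image. By Proposition \ref{azero}, $\dim F<\dim X$. By induction, the fibres of the algebraic reduction of $F$ have virtually nilpotent monodromy. Its Zariski closure is normal in $G$, so it is trivial.

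Lemma \ref{descent} now gives a dominant morphism $F\to Y$, where $Y$ is algebraic of dimension $d>0$ and has a large Zariski dense representation in $G$. By \cite[Theorem A]{CDY}, a smooth quasi-projective variety with a generically large, Zariski dense representation in a semisimple group is of log general type. Apply this to a resolution of $Y$ and pull back logarithmic pluricanonical forms. We get two sections of some $\Sym^m\Omega^d_{\bar F}(\log D)$ whose ratio is a nonconstant function. This contradicts Lemma \ref{const}.

So $N$ is solvable. If it is not nilpotent, it has the affine group of the line as a quotient. Then $H^1(F,\chi)\neq0$ for a character $\chi$ of infinite order. By \cite{BW}, the characters with $H^1(F,\chi)\neq0$ form a finite union of torsion translates of subtori. So infinitely many of them are torsion, and some finite abelian cover $F'$ has $b_1(F')>2\dim F$.

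This cover has more than $\dim F$ linearly independent logarithmic one-forms. Taking wedge products, we find a nonzero logarithmic $d$-form $\beta$, for some $d$, and a nonconstant meromorphic function $g$ such that $g\beta$ is logarithmic. For $c\in\bC$, the symmetric product of the Galois conjugates of $(g+c)\beta$ is a section of $\Sym^m\Omega^d_{\bar F}(\log D)$, where $m$ is the degree of the cover. Its ratio to the corresponding product for $\beta$ is the norm of $g+c$, which is nonconstant for some $c$. This again contradicts Lemma \ref{const}.\qed

\subsection{Proof of Theorem \ref{fibre}(2)}
By Lemma \ref{const}, the Albanese map $a:\bar F\to A_0$ is surjective, so it is injective on rational cohomology. Consider the divisors supported on $\bar F\setminus F$ whose line bundles are pulled back from $A_0$. Let $E_1,\dots,E_k$ be a basis of this lattice, and write $\cO(E_j)=a^*L_j$. A boundary divisor has a multiple in this lattice as soon as its class lies in $a^*H^2(A_0,\bQ)$.

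The canonical meromorphic sections $s_j$ of the $\cO(E_j)$ define a morphism
\[q:F\to Q=L_1^\times\times_{A_0}\dots\times_{A_0}L_k^\times.\]

We claim that $q$ is dominant. Otherwise the sections $d\log s_j$ of $\Omega^1_{\bar F}(\log D)/a^*\Omega^1_{A_0}$ are generically dependent. This sheaf is the restriction of the cokernel of
\begin{equation}\label{ev}
f^*f_*\Omega^1_{\bar X/\bar S}\to\Omega^1_{\bar X}(\log D)/f^*\Omega^1_{\bar S}.
\end{equation}
By Lemma \ref{const}, a nontrivial constant combination $\sum c_j\,d\log s_j$ vanishes on the general fibres of $a$.

Trivialize the $L_j$ on the universal cover of $A_0$ by the Appell--Humbert theorem, and put $h=\sum c_j\log s_j$. Away from $D$ and the critical locus of $a$, $h$ is locally a function of the linear coordinates on $A_0$. It is well defined up to affine functions. Its second derivatives are therefore meromorphic functions on $\bar F$. Their poles lie in a fixed divisor $D'$ of $\bar X$, the union of $D$ and the divisorial part of the degeneracy locus of \eqref{ev}. By Lemma \ref{const} for the sheaves $\cO(mD')$, they are constant. So $h$ is a quadratic polynomial and $dh$ has no residues. This means $\sum c_jE_j=0$, a contradiction.

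By construction, $q^*$ is an isomorphism on $H^1$ with rational coefficients. We show that it is injective on $H^2$. The mixed Hodge structure $H^2(Q)$ has $W_2=H^2(A_0)/\langle c_1(L_j)\rangle$, and its other types are $(2,1)$, $(1,2)$ and $(2,2)$. The kernel of $q^*$ is a mixed Hodge substructure. It contains no nonzero logarithmic two-form, because $q$ is dominant. So it lies in $W_2$, and there it vanishes by the choice of the $E_j$.

By Stallings' theorem \cite{Sta}, $q$ induces an isomorphism of Malcev completions. The group $\pi_1(Q)$ is a central extension of $\pi_1(A_0)$ by $\bZ^k$. The meridians map into $\bZ^k$, and they span $\bQ^k$ because the $E_j$ are independent.\qed

\section{Holomorphically convex coverings}\label{s:conv}

In this section we construct the required coverings of a manifold. To allow descent to a normal space later, we make them trivial over a given family of curves.

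\subsection{Preliminaries}
We use the following standard Hodge theory \cite{CKS,KK,Sai}. Let $P$ be a quasi-K\"ahler manifold. Let $H$ be a rational variation of Hodge structure of weight $w$ on $P$, polarized over $\bR$, with unipotent local monodromy. Then $H^k(P,H)$ has a mixed Hodge structure $(W,\cF)$ with weights at least $w+k$. The subspace $\cF^p$ is the hypercohomology of the $p$-th step of the filtered logarithmic de Rham complex. These structures extend to relative cohomology and are compatible with pullbacks, residues and cup products.

In particular, a class in $\cF^pH^1(P,H)$ is represented by a closed smooth form whose $(1,0)$-part has values in $\cF^{p-1}H$ and whose $(0,1)$-part has values in $\cF^pH$. Its local primitives are holomorphic modulo $\cF^pH$.

\begin{lem}\label{lebarz}
Let $W'\to W$ be a holomorphic map of manifolds, with $W$ holomorphically convex. Suppose that each compact subset of $W$ lies in an open set $\Omega$ such that every connected component of the preimage of $\Omega$ is proper over $\Omega$. Then $W'$ is holomorphically convex.
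\end{lem}

\begin{proof}
Let $W\to W_0$ be the Remmert reduction. The fibres of $W'\to W_0$ have compact connected components, so there is a Stein factorization $W'\to W_1\to W_0$ whose first map is proper. Every point of $W_0$ has a neighbourhood over which each component of $W_1$ is finite. By \cite[Th\'eor\`eme 1]{LeB}, a space with this property over a Stein space is Stein.
\end{proof}

\begin{setup}\label{setup}
Let $X$ be a quasi-K\"ahler manifold with the following data.
\begin{enumerate}
\item A morphism $f:\bar X\to\bar S$ with connected fibres onto a projective manifold, whose general fibre $F=\bar F\cap X$ satisfies the conclusion of Theorem \ref{fibre}(2).
\item A morphism $C\to X$ from a finite disjoint union of projective nodal curves.
\item A neat nonextendable complex representation $\rho$ of $\pi_1(X)$ that is trivial on $C$ and unipotent on $F$. It has a direct summand $\rho_\bQ$, defined over $\bQ$, with the same kernel on $\pi_1(F)$.
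\end{enumerate}
\end{setup}

Call a connected Galois covering of $X$ \emph{good} if it is holomorphically convex, trivializes $\rho$, and is trivial over $C$.

\begin{prop}\label{good}
In Setup \ref{setup}, $X$ has a good covering.
\end{prop}

The proof occupies the rest of the section. Every connected projective scheme receives a morphism from a connected projective nodal curve that is surjective on $\pi_1$: join Lefschetz curves on resolutions of its components. So on a projective modification of $X$ we may replace $C$ by curves with the same images in $\pi_1(X)$. Modifications do not affect holomorphic convexity, and we make them freely.

\begin{lem}\label{slice}
Let $X_2\to X$ be a torsor under a family of abelian varieties or under an algebraic torus, with Lie algebra bundle $\mathfrak a$. Suppose that $C$ lifts to $X_2$ and that $\tilde X_2$ is a good covering. If $\mathfrak a$ has a holomorphic section $z$ on $\tilde X_2$ such that $z(v\cdot x)=z(x)-v$ for $v\in\mathfrak a$, then $X$ has a good covering.
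\end{lem}

\begin{proof}
The closed submanifold $z^{-1}(0)$ is holomorphically convex, and it is identified with $\tilde X_2/\mathfrak a$. This is the Galois covering of $X$ whose group is the quotient of the group of $\tilde X_2$ by the image of the fundamental group of a fibre. It trivializes $\rho$ and is trivial over $C$.
\end{proof}

\subsection{The monodromy of the fibre}\label{ss:model}
Let $G$ and $N$ be the Zariski closures of $\rho(\pi_1(X))$ and $\rho(\pi_1(F))$. Then $G$ is connected and $N$ is a normal unipotent subgroup.

A finitely generated unipotent group of rational matrices has its Malcev completion as Zariski closure. So $N$ projects isomorphically to the closure of $\rho_\bQ(\pi_1(F))$. This gives $N$ a rational structure, and
\begin{equation}\label{rat}
\rho(\pi_1(X))\cap N\subset N(\bQ).
\end{equation}

Let $N_2\subset N$ be spanned by the meridians of $F$. Their images are central in $N$ and form a finite set that is permuted by $\pi_1(X)$. Since $G$ is connected, $N_2$ is central in $G$.

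Apply Lemma \ref{descent} to the representation in $G/N$. After modifications, $f$ maps $X$ to a Zariski open subset $S\subset\bar S$ that has normal crossing complement and is proper over the resulting space $Y$. So the representation in $G/N$ is defined and nonextendable on $S$. Put $P=f^{-1}(S)\subset\bar X$. \emph{From now on $D$ denotes $P\setminus X$.}

Over a Zariski open subset of $S$, the groups $H_1(\bar F,\bQ)$ form a variation of weight $-1$, polarized over $\bR$ by the K\"ahler class. It is semisimple, and its isotypic components are subvariations \cite{Del}. The local system $N/N_2$ is one of its quotients. Let $H$ be the sum of the isotypic components that are trivial or occur in $N/N_2$.

The monodromy of $H$ factors through $G/N$. So $H$ extends to a variation on $S$ and is trivial on $C$. Its local monodromy is quasi-unipotent by the monodromy theorem, hence unipotent by neatness.

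Residues of classes in $H^1$ along divisors inside $P$ have weight one. Therefore $W_0H^1(P,H)$ does not change when $P$ is replaced by a Zariski open subset. Over the locus where $f$ is smooth, the Leray spectral sequence degenerates. By strictness, there are thus classes
\begin{equation}\label{phi}
\varphi\in W_0H^1(P,H),\qquad\varphi_0\in\cF^0W_0H^1(P,H_\bC),
\end{equation}
with $\varphi$ rational, which both restrict on $\bar F$ to the projection $H_1(\bar F,\bQ)\to H$.

Each class defines an affine representation of $\pi_1(X)$. Call the setup \emph{split} if the classes can be chosen so that these representations are summands of $\rho_\bQ$ and of $\rho$, respectively. In that case $\varphi$ and $\varphi_0$ vanish on $C$, agree on $N$, and identify $N/N_2$ with $H$.

\subsection{An abelian scheme}

\begin{lem}\label{split}
It suffices to prove Proposition \ref{good} in the split case.
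\end{lem}

\begin{proof}
We first arrange that $\varphi|_C=\varphi_0|_C$. Let $R\subset H^1(C,H)$ be the image of the classes in $W_0H^1(P,H)$ that vanish on $\bar F$. Define $R'\subset H^1(C,H^*)$ in the same way from the lowest weight part of $H^1(P,H^*)$. Let $R^\perp$ be the annihilator of $R'$ under the intersection pairing on the normalization $C^\nu$. It is a rational mixed Hodge substructure.

Since $R$ is pure of weight zero, it injects into $H^1(C^\nu,H)$. The real polarization of $H$ identifies $R'$ with $R$, and it turns the pairing into a polarization of $H^1(C^\nu,H)$. A polarization is nondegenerate on Hodge substructures, so
\[H^1(C,H)=R\oplus R^\perp.\]
By strictness, we can change the classes \eqref{phi} so that both restrictions to $C$ lie in $R^\perp$. Their difference also lies in $R_\bC$, so it is zero.

Thus $c=\varphi|_C$ is a rational Hodge class. On each connected component $C_j$ it is a morphism of mixed Hodge structures from $H_1(C_j,\bQ)$ to a fibre of $H$. By strictness, its image is that of $H_1(C_j^\nu,\bQ)$.

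Next we find a subvariation $H'\subset H$ that contains these images and is polarized over $\bQ$. Push forward the inverse of the intersection form of $C_j^\nu$ to a rational bivector in the fibre of $H$. Under the real polarization it corresponds to an endomorphism $b_j$ of type $(0,0)$. This endomorphism is self-adjoint and semipositive for the Hodge metric, and its image is $c(H_1(C_j,\bR))$.

Project the bivector to the monodromy invariants, and let $\bar b_j$ be the corresponding endomorphism. On bivectors this projection is rational and respects the Hodge structure. On endomorphisms it is the orthogonal projection onto the subalgebra of flat endomorphisms, which is closed under adjoints. For a spectral projector $e$ of $\bar b_j$ we therefore have
\[\tr(e\bar b_j)=\tr(eb_j)\geq0.\]
So $\bar b_j$ is semipositive, and its kernel lies in that of $b_j$. The image $H'$ of $\sum\bar b_j$ is then a rational subvariation containing the images of $c$. It is polarized by the sum of the projected bivectors.

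Choose a lattice in $H'$ for which $c$ is integral. It defines an abelian scheme $A\to S$, which is algebraic by Borel's theorem. Let $\varphi_A\in H^1(A,H')$ be the class that is the identity on the fibres and vanishes on the zero section. It is a rational Hodge class of weight zero. By the exponential sequence, $c$ comes from a lift $C\to A$ along which $\varphi_A$ pulls back to $c$.

Put $X_2=X\times_SA$, fibred over $A$ with the same general fibre $F$. The classes $\varphi-\varphi_A$ and $\varphi_0-\varphi_A$ vanish on the lift of $C$. Adding their affine representations to $\rho_\bQ$ and $\rho$ gives a split setup on $X_2$.

Suppose this setup has a good covering. On it, $\varphi_0-\varphi_A$ has a primitive, which is holomorphic modulo $\cF^0H$. Project this primitive to $\operatorname{Lie}A=H'_\bC/\cF^0$ by the orthogonal projection $H_\bR\to H'_\bR$. Along the fibres of $A$, the resulting section is holomorphic and has the same periods as $v\mapsto-v$. So it satisfies the hypothesis of Lemma \ref{slice}.
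\end{proof}

\subsection{Line bundles}
Assume from now on that the setup is split. Let $\gamma_m$ be the meridian of a component $D_m$ of $D$. Then $\rho(\gamma_m)\in N$, and $\varphi(\gamma_m)=0$ because $\varphi$ is defined on $P$. So $\rho(\gamma_m)\in N_2(\bQ)$. For $\lambda\in\Hom(N_2(\bQ),\bQ)$, put
\[D_\lambda=\sum_m\lambda(\rho(\gamma_m))\,D_m.\]
Let $V\subset H^1(P,H)$ and $V'\subset H^1(P,H^*)$ be the kernels of restriction to $C$.

\begin{lem}\label{line}
After replacing $\lambda$ by a positive multiple, there are a line bundle $M$ on $\bar S$, a connection $\nabla$ on $L=\cO_P(D_\lambda)\otimes f^*M^{-1}$ compatible with the holomorphic structure, and finitely many closed forms $\alpha_i,\beta_i$ with the following properties.
\begin{enumerate}
\item The forms $\alpha_i$ and $\beta_i$ are filtered representatives of classes in $\cF^{p_i}V$ and $\cF^{1-p_i}V'$, and the Chern form of $\nabla$ is $\kappa=\sum\langle\alpha_i\wedge\beta_i\rangle$.
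\item On $C$, the $\alpha_i$ have primitives $x_i$ such that $\nabla+2\pi\ii\sum\langle x_i,\beta_i\rangle$ has a nowhere vanishing flat holomorphic section.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal J\subset H^2(P,\bQ)$ be the image of the cup product on $V\otimes V'$.

Let $G_\bQ$ be the Zariski closure of the image of $\rho_\bQ$, and put $G_1=G_\bQ/N$. The cocycle $\varphi$ gives $G_\bQ/N_2\cong H\rtimes G_1$. The central extension $G_\bQ$ and the functional $\lambda$ define a class $e\in H^2(H\rtimes G_1,\mathbb G_a)$. Its pullback to $P$ is $\pm[D_\lambda]$. Indeed, the extension is split on $X$, and the splitting takes the values $\lambda(\rho(\gamma_m))$ on the meridians.

In the Hochschild--Serre spectral sequence, the terms of total degree two are
\[H^2(G_1,\mathbb G_a),\qquad H^1(G_1,H^*),\qquad({\textstyle\bigwedge^2}H^*)^{G_1}.\]
The last two are represented by products of $\varphi$ with classes in $H^1(H\rtimes G_1,H^*)$. All such classes vanish on $C$. Hence
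\[[D_\lambda]\in\mathcal J+f^*H^2(S,\bQ).\]
By strictness, the Hodge class $[D_\lambda]$ in $H^2(P,\bQ)/\mathcal J$ comes from $H^2(\bar S,\bQ)$. This Hodge structure is polarizable, so the class comes from a Hodge class. After scaling $\lambda$, we obtain $M$ with $c_1(L)\in\mathcal J$.

By strictness again, $c_1(L)$ is the image of an element of $\cF^1(V\otimes V')$. This gives the forms $\alpha_i$ and $\beta_i$. The second hypercohomology of the first step of the logarithmic de Rham complex injects into $H^2(P,\bC)$, so the product class and the Chern class already agree in that hypercohomology. Restricting to $P$, we find that $\kappa$ differs from a Chern form of $L$ by the differential of a $(1,0)$-form. This gives $\nabla$ and proves (1).

On $C$ the variation $H$ is constant, and $\alpha_i$ has a primitive $x_i$. It is holomorphic modulo $\cF^{p_i}H$, hence locally constant modulo $\cF^{p_i}H$. So we may take $x_i$ with values in $\cF^{p_i}H$. Then $\langle x_i,\beta_i\rangle$ has type $(1,0)$, and the connection in (2) is flat and holomorphic. Let $\chi\in H^1(C,\bC/\bZ)$ be its holonomy. We must arrange that $\chi=0$.

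The cup product lifts to a morphism of mixed Hodge structures $V\otimes V'\to H^2(P,C;\bQ)$. Its image has weights at least two, while $H^1(C)$ has weights at most one. So the image injects into $H^2(P)$. The relative class of the pair $(\kappa,\sum\langle x_i,\beta_i\rangle)$ is therefore rational. Its reduction modulo $\bZ$ is, up to sign, the coboundary of $\chi$. After scaling $\lambda$ again, $\chi$ comes from $H^1(P,\bC)$.

The restriction to $\bar F$ of a class in $H^1(P,\bC)$ is invariant under monodromy, so it factors through $H$. Subtract the image of $\varphi$ under the corresponding flat functional $H_\bC\to\bC$. This does not change the restriction to $C$, and it leaves a class pulled back from $S$. By weights, $H^1(S)$ and $H^1(\bar S)$ have the same image in $H^1(C)$. So $\chi$ is the holonomy of a flat line bundle on $\bar S$. Twisting $M$ and $\nabla$ by this bundle proves (2).
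\end{proof}

\subsection{Proof of Proposition \ref{good}}
Choose a basis $\lambda_1,\dots,\lambda_k$ of $\Hom(N_2(\bQ),\bQ)$ to which Lemma \ref{line} applies. Let $B\to S$ be the fibre product of the $\bC^*$-torsors of the corresponding line bundles $M$. It is a quasi-projective variety. Put
\[X_2=X\times_SB,\qquad P_2=P\times_SB.\]
The sections of Lemma \ref{line}(2) trivialize these line bundles on $C$, so they lift $C$ to $X_2$.

Fix $\lambda$ in the basis. On $X_2$ the bundle $L$ has a tautological nowhere vanishing section $s_L$. Write $\nabla s_L=2\pi\ii\,\nu\otimes s_L$. Then $\nu$ has type $(1,0)$ and $d\nu=-\kappa$. On the universal cover of $X_2$ we can therefore solve
\[dx_i=\alpha_i,\qquad dy_i=\beta_i,\qquad dt=\nu+\sum\langle x_i,\beta_i\rangle.\]
The monodromy of $(x_i,y_i,t)$ is a representation $\sigma_\lambda$ in the semidirect product of a Heisenberg group with $\GL(H_\bC)$. It is trivial on $C$. It sends $\gamma_m$ to the central element $\lambda(\rho(\gamma_m))$, and it sends the loop in the corresponding $\bC^*$-fibre to the central element $-1$. The representation
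\[\rho'=\rho\oplus\bigoplus_j\sigma_{\lambda_j}\]
is neat.

\medskip\noindent\emph{Step 1. The representations $\rho'$ and $\rho$ have the same kernel on $\pi_1(F)$.}

The restrictions of $\alpha_i$ and $\beta_i$ to $\bar F$ are monodromy-equivariant maps from $H_1(\bar F)$ to $H_\bC$ and to $H_\bC^*\cong H_\bC$. They factor through $H$, since $H$ is a sum of isotypic components. So $\sigma_\lambda$ is central on the kernel of $\pi_1(F)\to H$.

On this kernel, $\sigma_\lambda-\lambda\circ\rho$ is a monodromy-invariant character that kills the meridians. Both representations are unipotent on $F$, so we may pass to the Malcev Lie algebra. By Setup \ref{setup}(1), the character gives an invariant functional on the kernel of $H_1(\bar F,\bQ)\to H$. That local system has no trivial constituent. Hence $\sigma_\lambda=\lambda\circ\rho$ on the kernel, which proves the assertion.

We may thus identify $N$ with the Zariski closure of $\rho'(\pi_1(F))$. Then $\sigma_\lambda=\lambda$ on $N_2$, and $\rho'(\gamma_m)\in N_2$ for every $m$.

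\medskip\noindent\emph{Step 2. The algebraic part.}

Let $\tau$ be $\rho'$ modulo $N$. It extends to $P_2$ and is trivial on the general fibre of $P_2\to B$.

We check that $\tau$ is nonextendable on $P_2$. A punctured disc with trivial monodromy extends in $S$, hence in $P$. Its loop is then homotopic in $P_2$ to a loop in a fibre $(\bC^*)^k$. On that loop $\rho$ is trivial, and the $\sigma_{\lambda_j}$ record the winding numbers. Its image lies in $N$ only if these numbers vanish, and then the disc extends in $P_2$.

Lemma \ref{descent} gives a proper morphism $P_2\to Y$, where $Y$ has Stein universal cover. By largeness, it contracts each connected component of $C$. Let
\[\Pi=\ker\big(\pi_1(X_2)\to\pi_1(Y)\big),\]
and let $W\to P_2$ be the corresponding covering. It is proper over the universal cover of $Y$, so it is holomorphically convex. By \eqref{rat}, $\rho'(\Pi)\subset N(\bQ)$.

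The local system $H$ is trivial on $W$. By the Riemann bilinear relations, the complex conjugate of $\cF^0H$ at one point is a complement to $\cF^0H$ at every point. So each $\cF^pH$ has a constant complement on $W$. In particular, $H_\bC/\cF^0$ is a trivial bundle with fibre $\bC^g$.

\medskip\noindent\emph{Step 3. The first layer.}

Let $W'\to W$ be the covering defined by $\Pi'=\Pi\cap\ker\varphi$. Since $\varphi_0=\varphi$ on $\Pi$, a primitive of $\varphi_0$ gives a holomorphic map $z:W'\to\bC^g$. Its periods are the images of the vectors $\varphi(\gamma)\in H$.

Over a relatively compact connected open set $\Omega\subset W$, these vectors lie in a finitely generated subgroup of $H$. Such a subgroup is discrete in $H_\bR\cong H_\bC/\cF^0$. So each component of the preimage of $\Omega$ in $W'$ is proper over $\Omega\times\bC^g$. By Lemma \ref{lebarz}, $W'$ is holomorphically convex.

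\medskip\noindent\emph{Step 4. The second layer.}

Let $\tilde X_2$ be the covering of $X_2$ defined by $\Pi\cap\ker\rho'$. It is Galois, trivializes $\rho$, and is trivial over $C$. It covers the complement of the preimage $D'$ of $D$ in $W'$.

Since $\rho'(\Pi')\subset N_2(\bQ)$, the functions $x_i$ and $y_i$ are single-valued on $W'$. Let $x_i'$ be the projection of $x_i$ to the constant complement of $\cF^{p_i}H$. It is holomorphic. Put
\[\zeta_\lambda=t-\sum\langle x_i',y_i\rangle.\]
Because $\cF^{p}H$ and $\cF^{1-p}H^*$ are orthogonal,
\[\bar\partial\zeta_\lambda=\sum\langle x_i-x_i',\bar\partial y_i\rangle=0.\]
So $\zeta=(\zeta_{\lambda_1},\dots,\zeta_{\lambda_k})$ is a holomorphic map $\tilde X_2\to\bC^k$. An element $\gamma\in\Pi'$ translates it by $\rho(\gamma)\in N_2(\bQ)=\bQ^k$. Thus $\operatorname{Im}\zeta$ is defined on $W'\setminus D'$. In terms of local equations $w_m$ for the components of $D'$,
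\[2\pi\operatorname{Im}\zeta=-\sum_m\rho(\gamma_m)\log|w_m|+O(1).\]
By nonextendability, no nontrivial combination of these vectors $\rho(\gamma_m)$ with nonnegative integer coefficients vanishes. The vectors are rational, so the same holds for real coefficients. Hence $|\operatorname{Im}\zeta|$ tends to infinity along $D'$.

Over a relatively compact connected open set $\Omega\subset W'$, the periods of $\zeta$ lie in a finitely generated, hence discrete, subgroup of $\bQ^k$. So each component of the preimage of $\Omega$ in $\tilde X_2$ is proper over $\Omega\times\bC^k$. By Lemma \ref{lebarz}, $\tilde X_2$ is a good covering.

Finally, the flow of $v\in\bC^k$ on the fibres of $B\to S$, acting by $\exp(2\pi\ii\,v)$, changes $\zeta$ by $-v$. Lemma \ref{slice} gives a good covering of $X$.\qed

\section{Proofs of Theorem \ref{main}, Theorem \ref{cover} and Corollary \ref{stein}}\label{s:proofs}

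It remains to bring an arbitrary representation into Setup \ref{setup} and to descend from a resolution.

\subsection{Preparation}
The next lemma is the analogue of \cite[Proposition 3.5]{Bru}.

\begin{lem}\label{fill}
Let $X$ be a quasi-K\"ahler manifold and $\rho$ a representation with torsion-free image. After blowing up $\bar X$ outside $X$, there is a Zariski open set $U\supset X$ on which $\rho$ extends to a nonextendable representation.
\end{lem}

\begin{proof}
At a boundary point, the kernel of $\rho$ on the local fundamental group $\bZ^k$ is cut out by finitely many integral linear forms $(m_1,\dots,m_k)$. Finitely many such forms suffice for all points. Blow up until the pullback of each divisor $\sum m_iD_i$ has disjoint positive and negative parts.

Now a product of local meridians with positive exponents is killed by $\rho$ only if each factor is. Let $U$ be the complement of the boundary components whose meridians are not killed.
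\end{proof}

\begin{prop}\label{prep}
Let $X$ be a connected normal quasi-K\"ahler space and $\rho$ a complex representation of $\pi_1(X)$ with image $\Gamma$. There exist
\begin{enumerate}
\item a torsion-free normal subgroup $\Gamma'\subset\Gamma$ of finite index, with associated \'etale cover $X'\to X$;
\item a resolution $X''\to X'$ and a quasi-K\"ahler manifold $U\supset X''$, mapping to $\bar X'$, to which $\rho$ extends;
\item a holomorphically convex Galois covering $\tilde U\to U$ that trivializes $\rho$, and whose restriction to $X''$ is pulled back from a covering of $X'$.
\end{enumerate}
Here $\bar X'$ is the normalization of $\bar X$ in $X'$. If $\rho$ is nonextendable, then $U=X''$.
\end{prop}

\begin{proof}
We may pass to finite index subgroups of $\Gamma$ and change its faithful representation. So assume $\Gamma$ is neat, with Zariski closure $G$. Let $\Gamma_F$ be the monodromy group of the general fibre of the algebraic reduction of a resolution of $X$.

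By Theorem \ref{fibre}, the Zariski closure of $\Gamma_F$ is the product of a torus $T$ and a unipotent group. The torus is normal in $G$, hence central, and $T\cap[G,G]$ is finite. So $\Gamma$ embeds in the linear group $G/T\times(\Gamma^{\mathrm{ab}}\otimes\bC)$. In this representation $\Gamma_F$ is unipotent.

Specializing the matrix entries to number fields and restricting scalars gives rational representations that separate the elements of $\Gamma$. They are unipotent on $\Gamma_F$. By induction on the Hirsch length, a finite sum $\rho_\bQ$ of them is injective on $\Gamma_F$. Add $\rho_\bQ$ to the representation, and choose $\Gamma'$ neat for the sum and normal in the original group.

By Hironaka's Chow lemma, $\bar X'$ has a projective resolution that is K\"ahler. This gives $X''$, and Lemma \ref{fill} gives $U$. The kernel of $\pi_1(X'')\to\pi_1(X')$ is normally generated by the fundamental groups of the fibres. Finitely many fibres suffice, since $\pi_1(X')$ is finitely presented. Let $C$ be a union of nodal curves mapping to these fibres, surjectively on fundamental groups.

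By Theorem \ref{fibre}, $U$ with its algebraic reduction satisfies Setup \ref{setup}. Proposition \ref{good} gives $\tilde U$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Apply Proposition \ref{prep} to a representation with finite kernel. The group of $\tilde U$ is a quotient of $\pi_1(X')$, so $\tilde U$ is finite over the $\Gamma'$-covering of $U$. That covering is therefore holomorphically convex. Let $W$ be its Remmert reduction.

The torsion-free group $\Gamma'$ acts properly, hence freely, on $W$. Put $Y=W/\Gamma'$. The map $U\to Y$ is proper and contracts the fibres of $X''\to X'$, so it induces $s:X'\to Y$. The closure of the graph of $s$ in $\bar X'\times Y$ is the image of $U$ under a proper map, so it is analytic.

Let $\Phi=\Gamma/\Gamma'$. The closure of the graph of $(s\circ g)_{g\in\Phi}$ in $\bar X'\times Y^\Phi$ is then analytic too. Its normalization $Z$ contains $X'$ as a dense Zariski open subset, carries an action of $\Phi$, and is proper over $Y^\Phi$. Set $X^+=[Z/\Phi]$.

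Since $Z$ is normal, $\pi_1(X')\to\pi_1(Z)$ is surjective. Its kernel is finite, because $\pi_1(X')\to\Gamma'$ factors through $\pi_1(Z)\to\pi_1(Y)$. This proves (1).

The covering $Z\times_{Y^\Phi}W^\Phi$ of $Z$ is proper over the Stein space $W^\Phi$, and its components have finite fundamental group. So the universal cover of $Z$, which is that of $X^+$, is holomorphically convex. This proves (2).

Finally, the universal cover of $X$ is a finite covering of a dense Zariski open subset of the universal cover of $Z$. By the Grauert--Remmert extension theorem, it extends to a finite ramified covering of the whole space. This extension is again holomorphically convex.\qed

\subsection{Proofs of Theorem \ref{cover} and Corollary \ref{stein}}
If $\rho$ is nonextendable, then $\tilde U$ is a proper modification of a Galois covering of $X'$. This covering is therefore holomorphically convex. A connected component of the fibre product over $X'$ of its conjugates under $\Gamma/\Gamma'$ is holomorphically convex and Galois over $X$. This proves Theorem \ref{cover}.

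If $\rho$ is also large, this covering contains no compact analytic subset of positive dimension, so it is Stein. The universal cover is then Stein, being a covering of a Stein space. This proves Corollary \ref{stein}(1).

If $\rho$ is any representation with infinite image, then $\tilde U$ is holomorphically convex and noncompact. So it has a nonconstant holomorphic function. The restriction of this function over $X''$ descends to a covering of $X'$. This proves Corollary \ref{stein}(2).\qed

\end{document}
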